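\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\BE}{\mathbb{E}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BV}{\mathbb{V}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\Lotimes}{\otimes^{\mathbb{L}}}
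\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

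\title[AFL for the Ginzburg--Rallis subgroup]{An Arithmetic Fundamental Lemma for the exterior cube: the case of the Ginzburg--Rallis subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compactify the Ginzburg--Rallis cycle, which W.~Zhang introduced in the Rapoport--Zink space of $p$-divisible groups of height six and dimension three. We then formulate an Arithmetic Fundamental Lemma for this cycle, and prove it for every odd prime $p$ and every function in the spherical Hecke algebra of $\GL_6(\BQ_p)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The conjecture of Beilinson and Bloch attributes the central zeros of motivic $L$-functions to algebraic cycles. In the Gross--Zagier formula and its conjectural generalizations, the cycle lies on a Shimura variety for a group $G$ and comes from a subgroup $H$. The relative trace formula method of W.~Zhang \cite{Z12} leads, at almost every prime, to a local identity called the arithmetic fundamental lemma (AFL). It equates an intersection number on a Rapoport--Zink (RZ) space with the derivative of an orbital integral. For $\mathrm U(n)\times\mathrm U(n+1)$ this identity is a theorem \cite{Z21,MZ,ZZ}, and its extension to the spherical Hecke algebra was proposed in \cite{LRZ}.

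Many central $L$-values are related to periods over a subgroup $H$ that is not reductive. No global cycle is known in this situation, but Zhang \cite{Z} showed that there can still be a local one, a moduli space of filtered $p$-divisible groups. He conjectured an AFL for the Bessel subgroups of unitary groups, and suggested that the construction should apply to other non-affine spherical varieties. His first example beyond the Gan--Gross--Prasad setting is the Ginzburg--Rallis subgroup $H=U\rtimes\GL_2$ of $\GL_6$, whose period is related to $L(1/2,\pi,\wedge^3)$ \cite{GR,PWZ}. It gives a cycle $\CM_H$ of dimension $5$ in an RZ space $\CM$ of dimension $10$. Two problems are left open in \cite[\S4]{Z}: to compactify $\CM_H\to\CM$, which is not proper, and to formulate an AFL.

In this paper we do both, and we prove the resulting AFL. Let $D$ be the quaternion division algebra over $\BQ_p$, so that $\GL_3(D)$ acts on $\CM$. We define a compactified cycle $\CZ_\psi$, weighted by an additive character $\psi$. For $g\in\GL_3(D)$ and a spherical Hecke function $f$ on $\GL_6(\BQ_p)$ we put $\Int(g,f)=\pair{g\CZ_\psi,f\CZ_{\bar\psi}}$. On the analytic side, Ginzburg and Rallis \cite{GR} represent the exterior cube $L$-function by an integral over $\GSp_6$ against a Siegel Eisenstein series. Pairing this integral with the Whittaker period leads to orbital integrals $\Orb(T,f,s)$, indexed by symmetric $3\times3$ matrices $T$.

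\begin{theorem}
Let $p$ be odd, let $f$ be any spherical Hecke function, and let $g\in\GL_3(D)$ be a regular element in normal form, with invariant $T$. Then the two cycles meet in a proper scheme, $\Orb(T,f,0)=0$, and
\[
\frac{d}{ds}\Big|_{s=0}\Orb(T,f,s)=\Int(g,f)\cdot\log p.
\]
\end{theorem}

The precise statement is Theorem \ref{th:AFL}. We also prove the corresponding fundamental lemma (FL), Theorem \ref{th:FL}. When $f$ is the unit and the diagonal entries of $T$ are units, the theorem reduces to a case of the formula of Gross and Keating \cite{GK}. In general the analytic side is a sum of derivatives of Siegel series with exponential sums as coefficients. Our results are local, and we make no claim about the global trace formula.

The proof does not use a description of the reduced scheme of $\CM$. A point of $\CZ_\psi$ is a $p$-divisible group with a flag whose graded pieces are $(Y,Y,Y)$. Freeing one piece gives three families of dimension six, with graded pieces $(Y,Y,Y_0)$, $(Y,Y_0,Y)$ and $(Y_0,Y,Y)$. Each carries two systems of divisors indexed by $D$, and neighboring families share a system. Each family also maps to an RZ space for $\GSpin_8$, and under this map the divisors become sums of Kudla--Rapoport (KR) divisors. It follows that the intersection numbers of the two systems are Fourier transforms of one another, up to a term determined by the generic fiber. The derivatives of the orbital integrals satisfy the same three relations, and by the FL the correction terms agree. An uncertainty principle then shows that the two sides are equal.

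The idea of comparing Kloosterman integrals through successive partial Fourier transforms and an uncertainty principle is due to Jacquet \cite{J}; see \cite{BP,MW} for later developments. The motion of the free piece imitates the exchange of roots in \cite{JPSS}. The separation into horizontal and vertical parts follows Li and Zhang \cite{LZ}. Their local arithmetic Siegel--Weil formula and their local modularity theorem are our main external inputs.

\subsection*{Notation}
Let $p$ be odd, $F=\BQ_p$, $O=\BZ_p$ and $\breve O=W(\overline{\mathbb F}_p)$. Let $\psi$ be a character of $F$ with kernel $O$. For a quadratic space $(V,Q)$ put $(x,y)=Q(x+y)-Q(x)-Q(y)$ and $\wh\varphi(y)=\int_V\varphi(x)\psi((x,y))\,dx$, with the self-dual measure. For a tuple $x$ in $V$ put $T(x)=\frac12((x_i,x_j))$ and $t_i=Q(x_i)$. The algebras $D^-=D$ and $D^+=\mathrm M_2(F)$ carry the reduced norm $Q$, so that $(x,y)=\tr(x\bar y)$. A triple $x$ in $D^\pm$ is \emph{regular} if all principal minors of $T(x)$ are non-zero. In $D$ this means that the triple is linearly independent over $F$.

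Let $\CH$ be the spherical Hecke algebra of $\GL_6(F)$. By linearity we always assume that $f\in\CH$ has a \emph{degree} $d$, meaning that it is supported on $\val\det=d$. If $\Lambda',\Lambda$ are lattices in a space of dimension six, with bases $g',g$, we put $f(\Lambda',\Lambda)=f(g'^{-1}g)$.

\section{The Ginzburg--Rallis cycle}

\subsection{RZ spaces}
Let $\BE$ be the supersingular $p$-divisible group of height two over $\overline{\mathbb F}_p$, with a principal polarization. Its algebra of quasi-endomorphisms is $D$. Let $\CM_n=\coprod_h\CM_n^h$ be the RZ space \cite{RZ} of $p$-divisible groups $X$ with a framing $\rho\colon X\dashrightarrow\BE^n$, where $h$ is the height of $\rho$. We call $h$ the height of the point. The space $\CM_n$ is formally smooth over $\breve O$ of relative dimension $n^2$, and $\GL_n(D)$ acts on it. Put $\CM=\CM_3$. A matrix over $D$ \emph{lifts} to a map $X\to X'$ if it is induced by a homomorphism. This is a closed condition \cite[Prop.~2.9]{RZ}.

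Unless stated otherwise, a \emph{point} of a formal scheme has values in the integers of a finite extension of $\breve O[1/p]$, inside a fixed algebraic closure. For a point $X$ of $\CM_n$ we write $\sT X\subset\sV X$ for the integral and rational Tate modules. The lattices in $\sV X$ correspond to the points $X'$ having the same Hodge filtration as $X$; we then write $X'\sim X$.

By the generic fiber of a formal scheme we mean the schemes $\Spec A[1/p]$, for the affine opens $\Spf A$. Points are dense in it. A set of points is \emph{closed} if it is the set of points of a closed formal subscheme. There is then a unique flat reduced such subscheme, its \emph{closure}. An open and closed part of the generic fiber gives a closed set. By Grothendieck--Messing theory \cite[Ch.~5]{RZ}, the completion of the generic fiber of $\CM_n$ at a point is that of the Grassmannian of Hodge filtrations. In this completion a homomorphism deforms exactly where it respects the filtrations.

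\subsection{The cycle and its compactification}\label{ss:cycle}
Let $v=(v_1,v_2,v_3)$ be a basis of the right $D$-space $D^3$. A point $X$ of $\CM$ is \emph{$v$-flagged} if the subisocrystals defined by $v_1$ and by $v_1,v_2$ come from subrepresentations of $\sV X$. These cut out a flag of saturated sublattices of $\sT X$. Its subquotients are the Tate modules of $p$-divisible groups, framed by $v$. We denote them by $X_1$, $X_2$, $X/X_1$ and $Y_j=X_j/X_{j-1}$. Quotients and extensions of points will always be formed on Tate modules.

Consider a point $X$ of $\CM_2$ which is, in this sense, an extension of a point $Y$ of $\CM_1^0$ by itself. Take the $O$-linear maps $s\colon\sT Y\to\sT X$ whose composite with $\sT X\to\sT Y$ is a scalar, modulo the maps of trace zero into the submodule $\sT Y$. This is a crystalline extension of $O$ by $O$, and the framing splits it rationally. The class of a section $s$ is therefore of the form $(\tau,1)$, for a well-defined
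\[
\tau=\tau(X)\in F/O.
\]
If $\iota\colon Y\to X$ is the inclusion, the map $s\mapsto\iota s^\vee+s\iota^\vee$ shows that $\tau$ is the unique class for which $\left(\begin{smallmatrix}\tau&1\\1&0\end{smallmatrix}\right)$ lifts to $X^\vee\to X$. For a $v$-flagged $X$ put $\tau_{12}=\tau(X_2)$ and $\tau_{23}=\tau(X/X_1)$, when these are defined.

\begin{definition}
Let $\Omega(v)$ be the set of $v$-flagged points such that $Y_1=Y_2=Y_3$ is a point of $\CM_1^0$. Let $\CZ_\psi(v)$ be the function on the points of $\CM$ which equals $\psi(\tau_{12}+\tau_{23})$ on $\Omega(v)$ and vanishes elsewhere. Put $\CZ_\psi=\CZ_\psi(\eps)$, where $\eps$ is the standard basis, and
\[
(f\CZ_\psi)(X)=\sum_{X'\sim X}f(\sT X',\sT X)\,\CZ_\psi(X').
\]
\end{definition}

\begin{remark}
The points of Zhang's space $\CM_H$ with $Y$ of height zero are those points of $\Omega(\eps)$ at which the maps $X_j\to X$ are closed immersions. Dropping this requirement is the compactification. Equivalently, $\Omega(\eps)$ consists of the points whose framed Galois representation is reduced to the group $H$.
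\end{remark}

For $i\in\{1,2,3\}$ let $\CB_i(v)$ be the set of $v$-flagged points of $\CM^d$ such that the two pieces $Y_j$, $j\ne i$, are the same point $Y$ of $\CM_1^0$. The remaining piece $Y_i$ has height
\begin{equation}\label{eq:h}
h=d-\val\Nrd(v).
\end{equation}
Define a weight $\varpi_i$ on $\CB_i(v)$ by $\varpi_3=\psi(\tau_{12})$, $\varpi_2=1$ and $\varpi_1=\psi(\tau_{23})$.

\subsection{Models}

\begin{lemma}\label{l:proper}
Let $\fX$ be a locally noetherian formal scheme over $\CM_n$, with $p$-divisible group $X$, and let $\iota\colon D^m\to D^n$ be injective. The locus in $\fX\times\CM_m^h$ where $\iota$ lifts to $X'\to X$ is proper over $\fX$. The same holds for surjections and maps $X\to X'$.
\end{lemma}

\begin{proof}
We may assume that $\fX$ is a noetherian scheme. Fix a lifting of $\BE$ and a left inverse $r$ of $\iota$. For large $N$, $p^Nr$ lifts to $X\to\BE^m$. On the locus in question $p^N\rho_{X'}$ is then an isogeny of fixed height, and this condition defines a projective $\fX$-scheme \cite[2.22]{RZ}. The second assertion is dual.
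\end{proof}

A \emph{model} is a flat reduced closed formal subscheme of some $\CM\times\prod_k\CM_{n_k}$ which is proper over $\CM$, or a disjoint union of such which is locally finite over $\CM$. The Hodge line bundle of $X\times X^\vee$ is ample on every proper subscheme of $\CM_n$, because such a subscheme maps finitely to a Siegel moduli space. So the proper morphisms below are projective. We algebraize them over affine bases without further comment.

A \emph{cycle} is a function on the points of $\CM$ whose non-zero level sets are closed, and have closures of pure dimension $5$ forming a locally finite family. Its support is the union of these closures.

\begin{proposition}\label{p:model}
The following are the sets of points of models with smooth generic fibers.
\begin{enumerate}
\item The pairs $X'\sim X$ with $X'\in\Omega(v)$ and $f(\sT X',\sT X)\neq0$. This model maps to $\CM$ by $X$ and has pure dimension $5$.
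\item The set $\CB_i(v)$. This model has pure dimension $6$.
\end{enumerate}
The subquotients of the flags and the natural maps between them are defined over the models. The weights $f(\sT X',\sT X)\CZ_\psi(v)(X')$ and $\varpi_i$ are locally constant on the models. Moreover $f\CZ_\psi$ is a cycle.
\end{proposition}

\begin{proof}
All the groups involved have prescribed heights, and in (1) a fixed power of $p$ lifts to $X'\to X$. Adjoin these groups to $\CM^d$ one at a time by Lemma \ref{l:proper}. Impose the closed conditions that the natural maps lift and that the relevant $Y_j$ coincide. On the generic fiber the $p$-divisible groups are \'etale. There it is an open and closed condition that a map be a saturated injection or a surjection on Tate modules, or that two lattices have a given relative position. Impose these conditions and take the closure.

The level sets of $\tau$ are closed, by its description in terms of $X^\vee\to X$. They form a locally finite family, since the matrices that lift somewhere on a quasi-compact set form a bounded set. We pass to the disjoint union of the closures of the level sets of the invariants $\tau$ and of the relative position.

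The completions of the generic fiber are those of the variety of Hodge filtrations that are compatible with the flag and have the prescribed equalities among their graded lines. This variety is a bundle of affine $3$-spaces over $\mathbb P^1$ in case (1), and over $\mathbb P^1\times\mathbb P^1$ in case (2). In case (1) the generic fiber is thus finite \'etale over its image in that of $\CM$, which gives the last assertion.
\end{proof}

\subsection{Intersection numbers}
Let $c,c'$ be cycles whose supports meet in a proper scheme, and let $Z_\lambda,Z'_{\lambda'}$ be the closures of their level sets. We define
\begin{equation}\label{eq:pair}
\pair{c,c'}=\sum_{\lambda,\lambda'\neq0}\lambda\lambda'\,\chi\bigl(\CM,\CO_{Z_\lambda}\Lotimes\CO_{Z'_{\lambda'}}\bigr),\qquad \Int(g,f)=\pair{g\CZ_\psi,f\CZ_{\bar\psi}}.
\end{equation}

\begin{lemma}\label{l:cone}
Let $\fX,\fX'$ be proper over $\CM$, with $\fX'$ flat over $\breve O$ of pure dimension $5$. Suppose that $\fY=\fX\times_\CM\fX'$ is the $p$-adic completion of a proper $\breve O$-scheme. Let $\CF$ be a coherent sheaf on $\fX$ of dimension at most $r$. Then the class of $\CF\Lotimes_{\CO_\CM}\CO_{\fX'}$ in $G_0(\fY)$ is a combination of integral subschemes of dimension at most $r-5$. If $r=5$ and $\fY$ is a scheme, its Euler characteristic depends only on the multiplicities of $\CF$ in dimension $5$, and does so linearly.
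\end{lemma}

\begin{proof}
The diagonal of $\CM$ is a regular immersion of codimension $9$. Filter $\CF\boxtimes\CO_{\fX'}$ by the powers of the ideal of $\fY$. The associated graded is a coherent sheaf of dimension at most $r+4$ on the normal bundle, a vector bundle of rank $9$ over $\fY$. By the spectral sequence of the filtration, our class is the derived restriction of this sheaf to the zero section. That operation lowers the dimension filtration by $9$ and induces the Gysin map on its graded pieces. Finally, the top-dimensional multiplicities of the graded sheaf are Samuel multiplicities. They are therefore additive in $\CF$, and vanish if $\dim\CF<r$.
\end{proof}

By the lemma and the projection formula, we may replace the second cycle in \eqref{eq:pair} by a weighted model which pushes forward to it. We may then replace the first cycle by any combination of coherent sheaves of dimension at most $5$ with the same multiplicities. In both steps the supports must still meet in a proper scheme.

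\section{Orbital integrals}

\subsection{Whittaker functions}\label{ss:whit}
Let $n$ be odd; we need $n=3$ and $n=7$. Give $F^{2n}$ the symplectic basis $e_1,e_1^*,\dots,e_n,e_n^*$, with $\pair{e_j,e_j^*}=1$. For $b\in\Sym_n(F)$ let $\mathbf n(b)$ fix each $e_j$ and send $e_j^*$ to $e_j^*+\sum_ib_{ij}e_i$. Let $w_i$ send $e_i\mapsto-e_i^*$, $e_i^*\mapsto e_i$ and fix the other basis vectors. Put $w=w_1\cdots w_n$.

Let $V^+$ and $V^-$ be the split and the non-split quadratic space of dimension $n+1$ and trivial discriminant. In the Weil representation of $\Sp_{2n}(F)$ on Schwartz functions on $(V^\pm)^n$, the element $\mathbf n(b)$ acts by $\psi(\tr bT(x))$, and $w_i$ acts by $\pm$ the Fourier transform in $x_i$. Let $I(s)$ be the normalized induction of $|\det|^s$ from the stabilizer of $\pair{e_1,\dots,e_n}$. For non-singular $T$ and a holomorphic section $\Phi_s$ put
\[
W_T(\Phi_s)=\int_{\Sym_n(F)}\Phi_s(w\mathbf n(b))\,\psi(-\tr bT)\,db.
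\]
The integral may be taken over any large lattice, independently of $s$.

We recall the local Siegel--Weil formula \cite{KR,Ku}. One has $I(0)=R^+\oplus R^-$, where $R^\pm$ consists of the functions $\Phi(g)=(g\varphi)(0)$ with $\varphi$ a Schwartz function on $(V^\pm)^n$. For such $\Phi$ and non-singular $T=T(x)$, $x\in (V^\pm)^n$, the number $W_T(\Phi)$ is a fixed non-zero multiple of $\int_{\Or(V^\pm)}\varphi(g^{-1}x)\,dg$. It is zero if $V^\pm$ does not represent $T$.

Normalize the spherical section $\Phi_s^\circ$ so that $W_T(\Phi_s^\circ)=1$ for $T\in\GL_n(O)$. Let $\Lambda=gO^{2n}$, $g\in\Sp_{2n}(F)$, be a self-dual lattice, and let $L\subset V^+$ be a self-dual lattice. Put $\Phi_{\Lambda,s}=g\Phi_s^\circ$ and $\varphi_{\Lambda,L}=g\one_{L^n}$. Then
\begin{equation}\label{eq:SW}
W_{T(x)}(\Phi_{\Lambda,0})=\sum_L\varphi_{\Lambda,L}(x),\qquad x\in(V^+)^n,\quad\det T(x)\neq0.
\end{equation}

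\subsection{The FL and the AFL}
Let $n=3$, so that $V^\pm=D^\pm$. Let $U\subset\GL_6$ be the group of upper triangular unipotent matrices with $2\times2$ blocks, with $\vol U(O)=1$. Let $T\in\Sym_3(F)$ have non-zero diagonal entries $t_j$, and put $\gamma_T=\diag(1,t_1,1,t_2,1,t_3)$.

A function $\ell$ on the self-dual lattices in $F^6$ has \emph{type $T$} if $\ell(\mathbf n(b)\Lambda)=\psi(\tr bT)\ell(\Lambda)$. For any lattice $\Lambda$ put $\ell_f(\Lambda)=\sum_{\Lambda'}f(\Lambda',\Lambda)\ell(\Lambda')$, with $\Lambda'$ self-dual, and define
\begin{equation}\label{eq:orb}
\Orb(T,f,\ell)=|t_1t_2t_3|\int_{U(F)}\ell_f(\gamma_TuO^6)\,\psi(-u_{23}-u_{45})\,du.
\end{equation}
The integrand has compact support, since on it the Gram matrix of the columns of $\gamma_Tu$ is bounded. We use two choices of $\ell$. For $\ell(\Lambda)=W_T(\Phi_{\Lambda,s})$ we write $\Orb(T,f,s)$. For $T=T(x)$, $x\in(D^+)^3$, and $\ell(\Lambda)=\varphi_{\Lambda,\mathrm M_2(O)}(x)$ we write $\Orb(x,f)$.

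Let $w_0$ be the antidiagonal permutation matrix in $\GL_3(D^\pm)$. For a regular triple $x$ we call $g_x=w_0\diag(x_1,x_2,x_3)$ a \emph{regular element in normal form}, with invariant $T(x)$. By the Bruhat decomposition, a generic element has this form up to upper triangular unipotent matrices on both sides. These act on $\CZ_\psi$ by a character.

For $u\in U$ let $\lambda(u)$ be the sum of the traces of the two blocks above the diagonal. For $x\in(D^+)^3$ put
\[
\Kl(x,f)=\iint_{U(F)\times U(F)} f(u'^{-1}g_xu)\,\psi(\lambda(u)-\lambda(u'))\,du\,du'.
\]

\begin{theorem}[FL]\label{th:FL}
For $f\in\CH$ and regular $x\in(D^+)^3$ we have $\Kl(x,f)=\Orb(x,f)$.
\end{theorem}

Integration over $\SO(D^+)$ turns the left side into the orbital integral of $f$ for $H\times H$, and, by \eqref{eq:SW}, turns the right side into $\Orb(T(x),f,0)$.

\begin{theorem}[AFL]\label{th:AFL}
Let $f\in\CH$ and let $x\in D^3$ be regular. Then the supports of $g_x\CZ_\psi$ and $f\CZ_{\bar\psi}$ meet in a proper scheme, $\Orb(T(x),f,0)=0$, and
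\[
\frac{d}{ds}\Big|_{s=0}\Orb(T(x),f,s)=\Int(g_x,f)\cdot\log p.
\]
\end{theorem}

The vanishing at $s=0$ holds because $\Phi_{\Lambda,0}\in R^+$ and $D^+$ does not represent $T(x)$.

\section{Fourier transforms and the FL}

\subsection{An uncertainty principle}

\begin{definition}
A \emph{chain of degree $d$} on $D^\pm$ consists of functions $\delta_i,\delta_i^*$ $(i=1,2,3)$ on regular triples, with the following properties.
\begin{itemize}
\item[(C1)] For fixed $x_j$, $j\ne i$, both $\delta_i$ and $\delta_i^*$ extend to Schwartz functions of $x_i$, and $\delta_i^*=\pm\wh{\delta_i}$.
\item[(C2)] $\delta_{i+1}^*=\psi\bigl((x_i,x_{i+1})/t_it_{i+1}\bigr)\,\delta_i$ for $i=1,2$.
\item[(C3)] $\val t_1$ and $\val t_3$ are bounded below on $\supp\delta_2$. Moreover $\val(t_1t_2t_3)\ge d$ on $\supp\delta_3$, and $\val(t_1t_2t_3)\ge-d$ on $\supp\delta_1^*$.
\end{itemize}
\end{definition}

\begin{lemma}\label{l:unc}
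Let $\varphi\neq0$ be a Schwartz function on $D^\pm$. Suppose that $\val Q\ge a$ on $\supp\varphi$ and $\val Q\ge b$ on $\supp\wh\varphi$.
\begin{enumerate}
\item We have $a+b\le0$. If $a+b=0$, then the space is $D^+$ and $\varphi$ is even.
\item Let $a=b=0$ and $c\in D^+$. If $(c,y)\in O$ for all $y\in\supp\varphi$ with $Q(y)\in O^\times$, then $Q(c)\in O$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In the Weil representation of $\SL_2(F)$, the function $\varphi$ is fixed by the upper unipotent matrices with entry in $p^{-a}O$ and by the lower ones with entry in $p^{-b}O$. If $a+b>0$ these generate $\SL_2(F)$, which is impossible. If $a+b=0$ they generate a $\GL_2(F)$-conjugate of $\SL_2(O)$, which contains $-1$. On $D$, with uniformizer $\Pi$, the function $\varphi$ is supported on $\Pi^aO_D$ and invariant under $\Pi^{-1-b}O_D$, so that $a+b\le-1$.

(2) Here $\varphi$ is fixed by $\SL_2(O)$, so $\wh\varphi=\varphi$. It is enough to prove that $(c,\supp\varphi)\subset O$, because $\varphi$ is then invariant under translation by $c$. By descending induction on the multiples $p^mc$, we may assume that $(pc,\supp\varphi)\subset O$. Consider the odd function
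\[
\varphi'(y)=\varphi(y)\bigl(\psi((c,y))-\psi(-(c,y))\bigr).
\]
It is supported on $Q\in pO$. Its Fourier transform $\varphi(y+c)-\varphi(y-c)$ is supported on $Q\in Q(c)+p^{-1}O$. Hence a conjugate of $\SL_2(O)$ acts on $\varphi'$ by a character. This character is trivial on the upper unipotent subgroup, hence trivial. So $\varphi'$ is even, and therefore zero. As $p$ is odd, this proves the claim.
\end{proof}

\begin{proposition}\label{p:unique}
A chain of degree $d$ vanishes in each of the following cases.
\begin{enumerate}
\item[(a)] The space is $D^-$.
\item[(b)] $\delta_3=0$ on $\val(t_1t_2t_3)=d$.
\item[(c)] $d=0$, and on $\supp\delta_2$ the elements $t_1,t_3$ are integral and not both units.
\end{enumerate}
\end{proposition}

\begin{proof}
By (C1) and (C2) it suffices to show that $\delta_2=0$. Suppose not. Let $k$ be the minimum of $\val t_1$ on $\supp\delta_2$. Then $\val t_1\ge k$ on $\supp\delta_1$ as well. Lemma \ref{l:unc}(1) in the variable $x_1$ shows that $\val(t_2t_3)\ge k-d$ on $\supp\delta_1=\supp\delta_2^*$.

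Fix $x_1$ with $\val t_1=k$ and $\delta_2(x_1,\cdot,\cdot)\ne0$, and let $j$ be the minimum of $\val t_3$ on the support of this function. Put $d'=d+1$ in case (b), and $d'=d$ otherwise. The lemma in the variable $x_3$ shows that $\val t_2\ge d'+j-k$ on this support.

Now choose $x_3$ with $\val t_3=j$ and $\varphi=\delta_2(x_1,\cdot,x_3)\neq0$. Then $\varphi$ satisfies the hypothesis of the lemma with $a=d'+j-k$ and $b=k-j-d$. This is a contradiction in cases (a) and (b).

In case (c) the space is $D^+$. Reversing the order of the variables, exchanging $\delta$ with $\delta^*$ and inverting $\psi$ preserves the hypotheses. We may therefore assume that $k$ is at most the minimum of $\val t_3$ on $\supp\delta_2$. Then $j\ge k\ge0$ and $j\geq1$. With $a=j-k$ we get $a+j\ge1$.

Consider all pairs $(x_2,x_3)$ with $\val t_2=a$ and $\val t_3=j$. By Lemma \ref{l:unc}(1), on these pairs $\delta_2$ is even in $x_2$, and $\delta_3^*=\psi(q)\delta_2$ is even in $x_3$, where $q=(x_2,x_3)/t_2t_3$. Changing the two signs in both possible orders gives $\psi(4q)=1$ wherever $\delta_2\ne0$. Thus $(x_2,x_3)\in p^{a+j}O$ there. Apply Lemma \ref{l:unc}(2) to $\varphi$, the split form $p^{-a}Q$ and $c=p^{-j}x_3$. It gives $-a-j\ge0$, a contradiction.
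\end{proof}

\subsection{The chain of orbital integrals}

\begin{proposition}\label{p:orb}
Let $f$ have degree $d$. There are finite linear combinations $\Xi_1,\Xi_2,\Xi_3$ of self-dual lattices in $F^6$, with $\Xi_i$ depending only on $f$ and the $t_j$ for $j\neq i$, such that the following holds. For $\ell$ of type $T$ put $o_i=\ell(\Xi_i)$ and $o_i^*=\ell(w_i\Xi_i)$.
\begin{enumerate}
\item $o_{i+1}^*=\psi(2T_{i,i+1}/t_it_{i+1})\,o_i$, and the support conditions \textup{(C3)} hold.
\item If $\val(t_1t_2t_3)=d+k$ with $k\geq0$, then $o_3=|t_1^4t_2^2|\Orb(T,f*S_k,\ell)$. Here $S_k\in\CH$ is the characteristic function of the integral matrices with $\val\det=k$.
\item If $f$ is the unit and $t_1,t_3\in O^\times$, then $\Xi_2$ is the lattice $O^6$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $E_j=\pair{e_j,e_j^*}$, and let $E_{<j}$ and $E_{>j}$ be the evident sums. For a coordinate subspace $S$ and a lattice $\Lambda$ put
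\[
[y,S,z]_\Lambda=\int_S\one_\Lambda(y+u)\,\psi(\pair{u,z})\,du.
\]
If $\pair{y,z}=0$, Fourier inversion gives
\begin{equation}\label{eq:poisson}
[y,S,z]_{\Lambda^\vee}=\vol(\Lambda)^{-1}[-z,S^\perp,-y]_\Lambda.
\end{equation}
With the convention $e_0/t_0=e_4/t_4=0$, define the following functions of $\Lambda$:
\begin{align*}
a_j&=[e_j,E_{<j},e_{j-1}/t_{j-1}]_\Lambda,& b_j(y)&=[t_je_j^*+y,\ E_{<j}+Fe_j,\ -e_j^*]_\Lambda,\\
a_j'&=[e_j,E_{>j},e_{j+1}/t_{j+1}]_{\Lambda^\vee},& b_j'(y)&=[t_je_j^*+y,\ E_{>j}+Fe_j,\ -e_j^*]_{\Lambda^\vee},
\end{align*}
and
\[
\omega_i=|p^d|^{7-2i}\prod_{j<i}a_jb_j(0)\cdot a_i\,[e_i^*,E_{>i},e_{i+1}/t_{i+1}]_{\Lambda^\vee}\cdot\prod_{j>i}a_j'b_j'(0).
\]
Let $N_j\simeq F$ be the unipotent subgroup of $\SL(E_j)$ fixing $e_j$, and let $N^i=\prod_{j\ne i}N_j$. The function $\omega_i$ transforms under $b\in N_j$, $j\ne i$, by $\psi(-bt_j)$. So we may put
\[
o_i=\int_{N^i\backslash\GL_6(F)}\omega_i(gO^6)\,\ell_f(gO^6)\,dg,\qquad\vol\GL_6(O)=1.
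\]

Only finitely many $N^i$-orbits of lattices contribute. Indeed a contributing $\Lambda$ has volume $|p^d|$ and lies within a bounded distance of $\Lambda^\vee$. Each of the six brackets in $\omega_i$ supplies a vector of $\Lambda$ or of $\Lambda^\vee$. For $j\ne i$ we use $N_j$ to remove the $e_j$-component of the vector supplied by $b_j$ or $b_j'$. The pairings of the six vectors are bounded. Working inwards from $j=1$ and $j=3$, we see that the vectors themselves are bounded. So $\Lambda$ contains a fixed lattice.

A choice of representatives now gives $o_i=\ell(\Xi_i)$, with $\Xi_i$ independent of $\ell$ and of $t_i$. Then $o_i^*$ is given by the same integral with $\omega_i(w_i^{-1}\Lambda)$ in place of $\omega_i(\Lambda)$.

Integrate first over $N_i$, and apply \eqref{eq:poisson}. Then $o_i$ and $o_i^*$ become integrals over $N_1N_2N_3\backslash\GL_6(F)$, in which the two middle factors of $\omega_i$ are replaced, respectively, by
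\[
|p^d|^{-1}a_i\,b_i(-e_{i+1}/t_{i+1})\qquad\text{and}\qquad|p^d|\,a_i'\,b_i'(e_{i-1}/t_{i-1}).
\]
Let $b$ have the entries $b_{i,i+1}=b_{i+1,i}=1/t_it_{i+1}$ and no others. Then $\mathbf n(b)$ sends $t_ie_i^*-e_{i+1}/t_{i+1}$ to $t_ie_i^*$, and $t_{i+1}e_{i+1}^*$ to $t_{i+1}e_{i+1}^*+e_i/t_i$. It fixes the other vectors, subspaces and characters that occur. Hence the weight for $o_{i+1}^*$ at $\mathbf n(b)\Lambda$ equals the weight for $o_i$ at $\Lambda$. This proves the identity in (1).

If $o_2\neq0$, then $t_1$ and $t_3$ are among the bounded pairings above. If $o_3\ne0$, then $\Lambda$ contains a lattice of volume $|t_1t_2t_3|$. If $o_1^*\ne0$, then $\Lambda^\vee$ does. This proves (C3).

The weight for $o_3$ is $\prod_ja_jb_j(0)$, an integral over six vectors. They are the columns of $n\gamma_Tu$, with $n\in N_1N_2N_3$ and $u\in U(F)$. The Jacobian of this parametrization is $|t_1^4t_2^2|\cdot|t_1t_2t_3|$. Unfolding the integral over $n$ gives (2). In (3), a contributing $\Lambda$ contains $e_1,e_1^*,e_3,e_3^*$ after translation by $N^2$. It then splits along the $E_j$, and the middle factors force $\Lambda=O^6$, with weight one.
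\end{proof}

\subsection{The chain of lattices and of cycles}\label{ss:chain}
We treat two settings at once. The \emph{arithmetic setting} is that of \S\ref{ss:cycle}. In the \emph{split setting}, $D$ is replaced by $D^+$, and a point of $\CM_n^h$ is a lattice of volume $|p^h|$ in $(F^2)^n$. The point $Y$ is always $O^2$, and $\tau$ is the trace of the upper block of an integral section. The pairing $\pair{\ ,\ }$ is the sum, over all lattices, of the product of two functions.

For $X\in\CB_i(v)$ let $X^\natural$ be $Y\times X_2$, $X$ or $(X/X_1)\times Y$, according as $i=1,2$ or $3$. It is flagged with graded pieces $(Y,Y_i,Y)$, with respect to an evident basis $v^\natural$. For $a,b\in D^\pm$ we define two functions supported on $\CB_i(v)$.
\begin{itemize}
\item $A_i(v;a)$ vanishes unless $v_3^\natural+v_2^\natural a$ lifts to a map $Y\to X^\natural/X^\natural_1$. In that case it equals $\varpi_i\psi(\tau)$, where $\tau$ is the invariant of the pulled-back extension of $Y$ by $Y$, framed by $v_1^\natural$ and $v_3^\natural+v_2^\natural a$.
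\item $B_i(v;b)$ vanishes unless the row $(1,b)$ lifts to a map $X_2^\natural\to Y$. In that case it equals $\varpi_i\psi(\tau)$, where $\tau$ is the invariant of the pushed-out extension, framed by $v_1^\natural$ and $v_3^\natural$.
\end{itemize}
Replacing $v_i$ by $v_ic$ replaces $a,b$ by $c^{-1}a,bc$. For $i=1,2$ we have
\begin{equation}\label{eq:AB}
\begin{aligned}
A_i(v;a)&=A_i(\dots,v_i,\ v_{i+1}+v_ia,\dots;0),\\
B_{i+1}(v;b)&=A_i(\dots,v_{i+1}-v_ib,\ v_i,\dots;0),
\end{aligned}
\end{equation}
where the displayed vectors are in positions $i$ and $i+1$. The first identity is immediate. Both sides of the second are supported on the points at which $X_{i+1}/X_{i-1}$ is the product of $Y$, along $v_i$, and of a second factor, along $v_{i+1}-v_ib$. On both sides the weight is $\psi(\tau)$, for the extension of $Y$ by $Y$ obtained by removing that second factor.

Put $\CC=w_0f\CZ_{\bar\psi}$. For a regular triple $x$ put
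\[
v^3=(\eps_1x_1,\eps_2x_2,\eps_3),\quad v^2=(\eps_1x_1,\eps_2,\eps_3\bar x_3^{-1}),\quad v^1=(\eps_1,\eps_2\bar x_2^{-1},\eps_3\bar x_3^{-1}).
\]
Let $h_i$ be the height \eqref{eq:h} for $v^i$, and put
\[
\nu_3=|t_1^4t_2^2|,\quad\nu_2=|p^{2d}t_1^2|,\quad\nu_1=|p^{4d}t_3^2|,\quad\nu_0=|p^{6d}t_2^2t_3^4|.
\]
Then $\nu_{i-1}=|p^{h_i}|^2\nu_i$, and none of $v^i,\nu_i,\nu_{i-1}$ involves $x_i$. Define
\[
\kappa_i(x)=\nu_i\pair{A_i(v^i;x_i),\CC},\qquad\kappa_i^*(x)=\nu_{i-1}\pair{B_i(v^i;\bar x_i),\CC}.
\]
In the arithmetic setting, Proposition \ref{p:fourier} will show that these numbers are defined. In the split setting only finitely many lattices of $\CB_i(v^i)$ lie in the support of $\CC$. Indeed such a lattice is within a bounded distance of $uO^6$, for a block lower unipotent $u$. The volumes of $uO^6\cap F^2$ and $uO^6\cap F^4$ are then bounded below, and this bounds $u$.

\begin{lemma}\label{l:C2}
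In both settings $\kappa$ satisfies \textup{(C2)} and \textup{(C3)}. In the split setting it is a chain.
\end{lemma}

\begin{proof}
Let $u$ be the elementary lower unipotent matrix with $(i+1,i)$ entry $-(x_i\bar x_{i+1})^{-1}$. By \eqref{eq:AB},
\[
B_{i+1}(v^{i+1};\bar x_{i+1})=u\cdot A_i(v^i;x_i).
\]
Also $\CC(uX)=\psi(\tr((x_i\bar x_{i+1})^{-1}))\,\CC(X)$. This gives (C2).

Suppose that $\kappa_2(x)\ne0$. At a common point of the supports (an $\overline{\mathbb F}_p$-point in the arithmetic setting) the two flags give maps $p^Nx_1\colon Y\to Y'$ and $p^N\bar x_3\colon Y'\to Y$. Here $Y'$ is the graded piece for $\CC$, and $N$ depends only on $f$. This bounds $\val t_1$ and $\val t_3$. Next, $A_3(v^3;x_3)\neq0$ requires a map $x_3\colon Y\to Y_3$, so that $\val t_3\ge h_3$. Likewise $B_1(v^1;\bar x_1)\ne0$ requires $\val t_1\ge-h_1$. This proves (C3).

In the split setting write $X^\natural=u(Y\oplus Y_i\oplus Y)$, with
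\begin{equation}\label{eq:u}
u=\begin{pmatrix}1&y'&z\\&1&y\\&&1\end{pmatrix}.
\end{equation}
The values of $A_i(v;a)$ and $B_i(v;b)$ at $X$ are $\varpi_i$ times
\begin{equation}\label{eq:heis}
\one_{\Hom(Y,Y_i)}(a-y)\,\psi\bigl(\tr(z+y'(a-y))\bigr),\qquad\one_{\Hom(Y_i,Y)}(b+y')\,\psi\bigl(\tr(z+by)\bigr).
\end{equation}
The Fourier transform of the first function at $\bar b$ is the second one, multiplied by $\vol\Hom(Y,Y_i)=|p^h|^2$. This proves (C1).
\end{proof}

\subsection{Proof of the FL}
Take $\ell(\Lambda)=\varphi_{\Lambda,\mathrm M_2(O)}(x)$ in Proposition \ref{p:orb}. Since $w_i$ acts by the Fourier transform, $o$ is a chain on $D^+$. We prove the following together with Theorem \ref{th:FL}.

\begin{proposition}\label{p:FL}
For every $f$, the chains $\kappa$ and $o$ on $D^+$ are equal.
\end{proposition}

\begin{proof}
We first claim that $\kappa_3(x)=\nu_3\Kl(x,f*S_k)$ when $\val(t_1t_2t_3)=d+k$. For a lattice $X$ of volume $|p^d|$, sum $\psi(\lambda(u))$ over the lattices $\diag(x)uO^6$ contained in $X$. The sum is empty unless $Y_1,Y_2\supset O^2$ and $Y_3\supset x_3O^2$, with respect to $v^3$. The character sums to zero unless $Y_1,Y_2\subset O^2$. In the remaining case there is a single term. So the sum is $A_3(v^3;x_3)(X)$, and the claim follows.

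Let $f$ be the unit. Then $\kappa_2$ and $o_2$ are supported on $t_1,t_3\in O$. If $t_1,t_3$ are units, then only $O^6$ can contribute to $\kappa_2$, and $\kappa_2=\prod_j\one_{\mathrm M_2(O)}(x_j)=o_2$. So $\kappa=o$ by Proposition \ref{p:unique}(c). In particular Theorem \ref{th:FL} holds for the unit.

If Theorem \ref{th:FL} holds for some $f$, then $\kappa=o$ for this $f$ by Proposition \ref{p:unique}(b). Hence the theorem holds for all $f*S_k$. Moreover, replacing $f(g)$ by $f(pg)$ has the same effect on both sides as replacing $x$ by $px$. For $\Orb$ this follows from $\gamma_{p^2T}=pm^{-1}\gamma_T$, where $m=\diag(p,p^{-1},p,p^{-1},p,p^{-1})$, and from $\varphi_{m^{-1}\Lambda,L}(px)=|p|^{-6}\varphi_{\Lambda,L}(x)$.

The Satake transforms of the $S_k$ are non-zero multiples of the complete symmetric polynomials. So the $S_k$ and the central translations generate $\CH$, and both statements follow.
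\end{proof}

\section{Connection to KR cycles}

\subsection{Derivatives of Whittaker functions}
Let $n$ and $V^\pm$ be as in \S\ref{ss:whit}. Suppose that $V^\pm=V^\flat\oplus P^\pm$, orthogonal sums in which $P^\pm$ are anisotropic planes. The two planes represent complementary subsets of $F^\times$. Write $x=x^\flat+x^\perp$ accordingly.

For a Schwartz function $\varphi$ on $V^+$ let $\bar\varphi(x^\flat,t)$ be the mean of $\varphi(x^\flat+y)$ over the circle $\{y\in P^+\mid Q(y)=t\}$, and zero if this circle is empty. For $h\in\BZ$ and $x\in V^-\smallsetminus V^\flat$ put
\begin{equation}\label{eq:S}
\CS_h\varphi(x)=\sum_{h\le j\le\val Q(x^\perp)}p^j\int_{p^jO}\bar\varphi(x^\flat,t)\,dt.
\end{equation}
The proportions of $p^jO$ and of $p^{j+1}O$ represented by $P^+$ add up to one. Hence
\begin{equation}\label{eq:log}
\CS_h\varphi(px)-\CS_h\varphi(x)=\varphi(0)\qquad\text{for small non-zero }x\in P^-.
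\end{equation}

Fix a basis of $V^\flat$, and let $T[x]$ be the matrix $T$ of this basis followed by $x$. For $\Phi\in I(0)$ let $W^\pm(\Phi)$ be the function $x\mapsto W_{T[x]}(\Phi)$ on $V^\pm\smallsetminus V^\flat$. The groups $\Or(P^\pm)$ are compact. So the local Siegel--Weil formula shows that $W^\pm(\Phi)$ extends to a Schwartz function, and that $W^\pm(w_n\Phi)=\pm\wh{W^\pm(\Phi)}$. For a holomorphic section with $\Phi_0\in R^+$ put
\[
\partial W(\Phi)(x)=\frac1{\log p}\,\frac d{ds}\Big|_{s=0}W_{T[x]}(\Phi_s),\qquad x\in V^-\smallsetminus V^\flat.
\]

\begin{lemma}\label{l:der}
Let $\varphi=W^+(\Phi_0)$. For each $h$ there is a Schwartz function $\theta$ on $V^-$ such that
\[
\partial W(\Phi)=\CS_h\varphi+\theta,\qquad\partial W(w_n\Phi)=\CS_{-h}\wh\varphi-\wh\theta.
\]
\end{lemma}

\begin{proof}
We first pass to an open cell, as in the theory of Fourier--Jacobi coefficients \cite{Ik}. Let $E=\pair{e_1,\dots,e_n}$ and $E^\flat=\pair{e_1,\dots,e_{n-1}}$, and let $T^\flat$ be the matrix of the basis of $V^\flat$. Average the right translates of $\Phi_s$ against $\psi(-\tr bT^\flat)$, over a large lattice in $\Sym^2E^\flat$. This commutes with $w_n$ and does not change $W_{T[x]}$. Suppose that $g^{-1}E$ contains a primitive vector $e\in E^\flat$. Then $\Phi_s(g\mathbf n(b))=\Phi_s(g)$ for $b\in e\cdot E^\flat$, and the character is non-trivial on these $b$, since $T^\flat$ is non-singular. So we may assume that $\Phi_s$ vanishes in a fixed neighborhood of the set where $gE^\flat\cap E\ne0$.

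Let $\Delta(g)$ and $\Delta^*(g)$ be the determinants in $F^{2n}/E$ of $ge_1,\dots,ge_{n-1}$ followed by $ge_n$ and by $ge_n^*$, respectively. The function $H_h=\max(|\Delta|,|p^h\Delta^*|)$ does not vanish on the support of $\Phi_s$, and $H_h^s\Phi_s\in I(0)$. Write
\[
H_h^s\Phi_s=\Phi_0+s\log p\cdot\Phi'+O(s^2),\qquad\theta=W^-(\Phi').
\]
We have
\[
\log_pH_h(w\mathbf n(b))=\log_p\max(1,|p^hb_{nn}|)=\sum_{j\ge h}\bigl(1-\one_{p^{-j}O}(b_{nn})\bigr).
\]
The function $\Phi_0(w\mathbf n(b))$ is the Fourier transform of the integrable function $T\mapsto W_T(\Phi_0)$. Its integral against $\psi(-\tr bT)$ over a lattice $B$ is therefore the mean of the latter function over $T+B^\vee$. Take $T=T[x]$, near which that function vanishes, and let $B$ grow. The terms $1$, and the terms with large $j$, contribute nothing. The term $\one_{p^{-j}O}(b_{nn})$ contributes the mean of $\bar\varphi(x^\flat,t)$ over $t\in Q(x^\perp)+p^jO$. This mean is the $j$-th term of \eqref{eq:S} if $j\le\val Q(x^\perp)$, and it is zero otherwise. The first formula follows.

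For the second formula, note that $H_h(gw_n)=|p^h|H_{-h}(g)$. For the pair $(w_n\Phi,-h)$ the role of $\Phi'$ is thus played by $w_n\Phi'$ plus a multiple of $w_n\Phi_0$. Since $W^-$ vanishes on $R^+$, the first formula for this pair is the second formula.
\end{proof}

\subsection{The GSpin RZ space}
Now let $n=7$ and
\[
\BV=V^-=D\oplus\pair{\xi_1,\eta_1}\oplus\pair{\xi_2,\eta_2},
\]
with hyperbolic pairs $(\xi_j,\eta_j)=1$. Let $\CN$ be the height zero component of the basic RZ space for the split group $\GSpin_8$ \cite{Kim,HP}. Its points are framed crystalline representations with values in $\GSpin_8(O)$ \cite{Kim,SW}, and its space of special quasi-endomorphisms is $\BV$. For anisotropic $x\in\BV$, the locus $Z(x)$ where $x$ lifts is a Cartier divisor, possibly empty: the KR divisor.

Let $\BV^\flat\subset\BV$ be the orthogonal complement of an anisotropic plane $P^-$. Let $\zeta$ be a point of $\CN$ at which a lattice in $\BV^\flat$ lifts. Its \'etale realization is a self-dual lattice $L_\zeta\subset V^+=\BV^\flat\oplus P^+$, well defined up to $\Or(P^+)$. For $x\notin\BV^\flat$ let $m_\zeta(x)$ be the valuation at $\zeta$ of an equation of $Z(x)$, with $\val p=1$. It is finite.

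We call a function on a dense open subset of $\BV$ \emph{modular} if it extends to a Schwartz function $\theta$ with $\wh\theta=-\theta$. We use the following results of Li and Zhang.
\begin{itemize}
\item[(LZ1)] Fix a basis of $\BV^\flat$, spanning a lattice $M$. The derived intersection number of the divisors of this basis with $Z(x)$ is $\partial W(\Phi^\circ)(x)$ \cite[Thm.~1.2.1]{LZ}. Its horizontal part is $\sum_\zeta m_\zeta(x)$, over the finitely many points at which $M$ lifts. Its vertical part is a modular function of $x$ \cite[\S7]{LZ}.
\item[(LZ2)] For every proper curve $C\subset\CN^{\rm red}$, the function $x\mapsto\deg\CO(Z(x))|_C$ is modular. Indeed $C$ lies in a Deligne--Lusztig variety, on which it is numerically equivalent to a rational combination of the lines attached to vertex lattices $\Lambda$ of type $4$ \cite[\S6]{LZ}. For such a line the function is $\one_{\Lambda^\vee\cap Q^{-1}(O)}-p\one_\Lambda$, which is modular \cite[\S7]{LZ}.
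\end{itemize}

\begin{proposition}\label{p:point}
The function $m_\zeta-\CS_0\one_{L_\zeta}$ is modular.
\end{proposition}

\begin{proof}
Apply Lemma \ref{l:der} to $\Phi^\circ=w_7\Phi^\circ$, and use \eqref{eq:SW} and (LZ1). After M\"obius inversion over the integral lattices containing $M$, we find that
\begin{equation}\label{eq:M}
\sum_{L_\zeta\cap\BV^\flat=M}m_\zeta-\sum_{L\cap\BV^\flat=M}\CS_0\one_L
\end{equation}
is modular. The self-dual lattices $L$ in the second sum form one orbit under $\Or(P^+)$, by Witt's theorem for primitive sublattices of a unimodular lattice \cite[Cor.~5.4.1]{Ki}. So the terms of the second sum are equal.

We show that the terms of the first sum are equal too. Allow $\zeta$ to lie on either component of the RZ space modulo $p^\BZ$. Let $K/F$ be the quadratic field which splits $P^-$. Then the points $\zeta$ are the pairs $(l,L)$, where $l$ is one of the two isotropic lines in $P^-\otimes K$, and $L$ is a self-dual lattice in $\BV^\flat\oplus P_l$. Here $P_l\simeq P^+$ is the crystalline representation attached to $(P^-,l)$.

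The group $\Or(P^-)$ acts on these points by changing the framing, and $m_{g\zeta}(gx)=m_\zeta(x)$. (For reflections, view the space as a KR divisor in the RZ space for $\GSpin_9$.) The Weil group of $F$ acts through the descent datum. This action commutes with $\Or(P^-)$ and does not change $m_\zeta$. By Lubin--Tate theory, the Weil group of $K$ acts on $P_l$ by $y\mapsto(y/\bar y)^{\pm1}$, $y\in K^\times$, and hence through all of $\SO(P_l)\simeq\SO(P^-)$. So $m_\zeta$ is invariant under $\SO(P^-)$, and therefore under $\Or(P^-)$. It follows that $m_\zeta$ depends only on the orbit of $\zeta$ under the product of the two groups.

Compose a reflection of $P^-$ with an element of the Weil group which is non-trivial on $K$. The result fixes $l$, and acts on $P_l$ by an isometry which inverts $\SO(P_l)$, that is, by a reflection. So the product group is transitive on the points with a given $M$, as required.

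By \eqref{eq:M}, the function $m_\zeta-c\,\CS_0\one_{L_\zeta}$ is modular for some constant $c$. For small non-zero $x\in P^-$, Grothendieck--Messing theory expresses $m_\zeta(x)$ as the valuation of a linear function of $x$. Thus $m_\zeta(px)=m_\zeta(x)+1$, and \eqref{eq:log} gives $c=1$.
\end{proof}

\subsection{The map to the GSpin RZ space}
Let $P$ be the group of block upper triangular matrices in $\GL_6$ with diagonal $(m,m_0,m)$ and $\det m=\det m_0$. Put $L_0=\mathrm M_2(O)\oplus\pair{\xi_1,\eta_1,\xi_2,\eta_2}_O$. We define a homomorphism $P\to\GSpin(L_0)$ over $O$. The Levi factor of $P$ is $\GSpin(\mathrm M_2(O))$, acting by $a\mapsto m_0am^{-1}$. On the unipotent radical, in the coordinates \eqref{eq:u}, we exponentiate the map of Lie algebras
\[
(y,y',z)\longmapsto y\,\xi_1-\bar y'\,\xi_2+\tr(z)\,\xi_2\xi_1
\]
into the Clifford algebra. Then $P$ fixes $\xi_1$ and $\xi_2$, and for $a\in\mathrm M_2(O)$ we have
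\begin{gather*}
ua=a-(a,y)\xi_1+\tr(y'a)\xi_2,\qquad u\eta_1=\eta_1+y-Q(y)\xi_1+\tr(z)\xi_2,\\
u\eta_2=\eta_2-\bar y'+\tr(y'y-z)\xi_1-Q(y')\xi_2.
\end{gather*}
These formulas give the following identifications of $P$-modules. Let $\Sigma=(O^2)^3$ be the standard module, and let $P$ act on $O^2$ through $m$.
\begin{itemize}
\item[(i)] $\xi_2^\perp/O\xi_1$ is the module of maps $O^2\to\Sigma$ with scalar last block, where only the trace of the first block is retained. The vector $\eta_1+a+\tau\xi_2$ is the column with blocks $(*,a,1)$ and $\tr(*)=\tau$. Dually, $\xi_1^\perp/O\xi_2$ is a module of maps $\Sigma\to O^2$, and $\eta_2+\bar b+\sigma\xi_1$ is the row $(1,b,*)$ with $\tr(*)=\sigma$.
\item[(ii)] The half-spin module $O^2\oplus\xi_1O^2\oplus\xi_2O^2\oplus\xi_2\xi_1O^2$, on which the Levi factor acts by $(m,m_0,m_0,m)$, is a subquotient of $\Sigma\oplus(\Sigma^\vee\otimes\det m)$. One takes the fiber product over the common top quotient and identifies the two bottom submodules, with the sign that makes the corner entry $z+\bar z$.
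\end{itemize}

\begin{proposition}\label{p:KR}
Suppose that $h=0$ in \eqref{eq:h}. The model $\pi\colon\fB\to\CM$ of $\CB_i(v)$ can be chosen with a morphism $\jmath\colon\fB\to\CN$ such that the following holds for $a,b\in D^\times$. The functions $A_i(v;a)$ and $B_i(v;b)$ are cycles. Their multiplicities are the multiplicities in dimension $5$ of, respectively,
\begin{gather*}
\sum_{\sigma,\tau\in F/O}\psi(\tau)\,R\pi_*\bigl(\varpi_i\,\CO_{\jmath^{-1}Z(\eta_1+a+\sigma\xi_1+\tau\xi_2)}\bigr),\\
\sum_{\sigma,\tau\in F/O}\psi(-\sigma)\,R\pi_*\bigl(\varpi_i\,\CO_{\jmath^{-1}Z(\eta_2+\bar b+\sigma\xi_1+\tau\xi_2)}\bigr).
\end{gather*}
The inverse images which occur are Cartier divisors on $\fB$, and the sums are locally finite.
\end{proposition}

\begin{proof}
\emph{The morphism.} At a point of $\CB_i(v)$ the groups $Y$ and $Y_i$ have height zero, so the polarization of $\BE$ lifts to both. Hence $\sT X^\natural$ is a framed crystalline representation with values in $P(O)$. Its push-out to $\GSpin(L_0)$ is a point of $\CN$.

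The half-spin representation is a central isogeny $\GSpin_8\to\mathrm{GSO}_8$ followed by a closed embedding. The isogeny induces isomorphisms on components of RZ spaces (\cite[\S4]{Sh}, \cite[\S5]{PR}), and the embedding induces a closed immersion \cite[Thm.~4.9.1]{Kim}. So $\CN$ is closed in $\CM_4$. By (ii), the image of our point in $\CM_4$ is a subquotient $X^+$ of $X^\natural\times(X^\natural)^\vee$. We adjoin $X^+$ to the model, as in the proof of Proposition \ref{p:model}. The resulting morphism $\fB\to\CM_4$ factors through $\CN$, since it does so on points and $\fB$ is flat and reduced.

For the same reason $\xi_1$ and $\xi_2$ lift on $\fB$. So the divisors depend only on $\sigma,\tau$ modulo $O$, and we may choose anisotropic representatives. The sums are locally finite because the vectors that lift somewhere on a quasi-compact set are bounded.

\emph{The generic fiber.} By (i), the vector $\eta_1+a+\sigma\xi_1+\tau\xi_2$ lifts at a point if and only if three conditions hold: the map $v_3^\natural+v_2^\natural a$ lifts to $Y\to X^\natural/X_1^\natural$, the class of $\tau$ is the invariant of the pulled-back extension, and $Q(a)+\sigma\in O$. The dual statement holds for $\eta_2+\bar b+\sigma\xi_1+\tau\xi_2$. There the invariant is $-\sigma$, since the off-diagonal blocks of a section and of the corresponding retraction are opposite.

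In the variety of Hodge filtrations from Proposition \ref{p:model}, each lifting condition is a smooth divisor. For $A_3$ and $B_1$ it is the inverse image of the graph of $a$ or $b$ in $\mathbb P^1\times\mathbb P^1$. In the other cases it prescribes one affine coordinate. Thus each inverse image $\fD=\jmath^{-1}Z(x)$ is a Cartier divisor with smooth generic fiber. As $\pi$ is injective on points, the horizontal multiplicities are as stated.

\emph{The special fiber.} It remains to show that $\pi(\fD)$ has no component of dimension $5$ in characteristic $p$. Suppose that it has one. Let $R$ be the complete local ring of $\CM$ at an $\overline{\mathbb F}_p$-point of this component, and let $\fB_R$ be the projective $R$-scheme obtained from $\fB$. It is flat over $\breve O$ of dimension $6$. So $\fD$ contains an irreducible component $C$ of the special fiber of $\fB_R$, whose image in $\Spec R$ has dimension $5$.

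Let $J\subset\GL_3(D)$ be generated by the unipotent radical of the flag $v$ and by $\SL_1(D)$ in position $i$. This group acts on $\fB$, compatibly with $\pi$ and $\jmath$. A compact open subgroup fixes our $\overline{\mathbb F}_p$-point and permutes the finitely many components. So a Zariski dense subgroup of $J$ preserves $C$. Consequently $\xi_1$, $\xi_2$ and the span of $Jx$ lift rationally on $C$. By the formulas above, and since $a,b\ne0$, these vectors span a space which contains $D\oplus\pair{\xi_j,\eta_j}$ for $j=1$ or $2$.

The even Clifford algebra of that space is $\mathrm M_2(D)\times\mathrm M_2(D)$, and it acts up to isogeny on $X^+$ over $C$. A non-zero module for this algebra has dimension at least $8$, whereas the \'etale part of $X^+$ has height at most $4$. So the \'etale part vanishes at the generic point of $C$. Up to isogeny, $Y$ and $Y_i$ are subquotients of $X^+$, and $X$ is an iterated extension of them. Indeed this is true at closed points, and for a homomorphism both surjectivity and finiteness of the kernel pass to generizations. So $X$ is supersingular along $C$. But the supersingular stratum of $\Spec R/p$ has dimension $3$ \cite[Thm.~3.2]{Oo}. This is a contradiction.
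\end{proof}

\section{Intersection numbers of Ginzburg--Rallis cycles}

We now work in the arithmetic setting. Fix $i$ and linearly independent $x_j\in D$, $j\ne i$. Let $V^\flat\subset D$ be their span, which we also embed isometrically in $D^+$. Put $v=v^i$ and $h=h_i$. Write $\Xi_i=\sum_\Lambda c_\Lambda\Lambda$ for the combination in Proposition \ref{p:orb}, and put
\[
\Phi_s=\sum_\Lambda c_\Lambda\Phi_{\Lambda,s},\qquad\varphi=W^+(\Phi_0).
\]
Here $x_i$ plays the role of the last variable in Lemma \ref{l:der}.

\subsection{An auxiliary curve}
Let $\fB$ be a model of $\CB_i(v)$, and let $\fC$ be the model for $\CC$ from Proposition \ref{p:model}(1). On $\fC$ we have a group $X'$, flagged by $(\eps_3,\eps_2,\eps_1)$, whose graded pieces are all equal to a group $Y'$. Put $\fY=\fB\times_\CM\fC$.

\begin{proposition}\label{p:curve}
The formal scheme $\fY$ is the $p$-adic completion of a projective $\breve O$-scheme. Its generic fiber is finite, and is a transversal intersection. At each of its points, $V^\flat\subset\Hom(Y,Y')\otimes\BQ$.
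\end{proposition}

\begin{proof}
Consider $p$-divisible groups over $\fY$, with morphisms $\Hom\otimes\BQ$, where the homomorphisms are defined over the whole formal scheme. A morphism which is invertible on the framing objects is invertible, because its height is constant. The two flags are opposite, so the composites $X_j\to X\simeq X'\to X'/X'_{3-j}$ are invertible. Hence the coordinate projectors of $D^3$ are morphisms of $X$. It follows that $v$ gives an isomorphism $Y_1\times Y_2\times Y_3\simeq X$, and $\eps$ an isomorphism $Y'^3\simeq X$. Therefore $V^\flat\subset\Hom(Y,Y')\otimes\BQ$.

In particular a fixed non-scalar element of $D$ lifts to $Y$. This defines a divisor in $\CM_1^0$ which is finite over $\breve O$ \cite{GK}. Also a fixed quasi-isogeny lifts to $Y^3\to X$. By Lemma \ref{l:proper}, $\fY$ is proper over $\Spf\breve O$, and hence projective.

A Hodge filtration compatible with both flags is the direct sum of its three graded lines. It is determined by the line of $Y$, which must be an eigenline of $x_j^{-1}x_k$, where $\{i,j,k\}=\{1,2,3\}$. So the two varieties of Hodge filtrations meet in two reduced points. They are smooth of dimensions $5$ and $4$, in a Grassmannian of dimension $9$.
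\end{proof}

At a point of $\fY$ we have $\sV X=(\sV Y')^3$. After a choice of symplectic bases of $\sT Y$ and $\sT Y'$, the points of $\fY$ above a given pair $(Y,Y')$ are exactly the pairs of lattices summed over in the split setting of \S\ref{ss:chain}. The weights are the same.

\begin{lemma}\label{l:CM}
Consider the pairs $(Y,Y')$ of points of $\CM_1^0$ with $V^\flat\subset\Hom(Y,Y')\otimes\BQ$. One can choose isometries $\Hom(\sV Y,\sV Y')\simeq D^+$, compatible with $V^\flat$, such that $L=\Hom(\sT Y,\sT Y')$ runs once through the self-dual lattices in $D^+$. The sum over these pairs of the split functions $\kappa_i$ is then $\varphi$.
\end{lemma}

\begin{proof}
Let $K=F[x_j^{-1}x_k]$. For each of the two eigenlines identify $\sV Y$ with $K$ as a $K$-module, and identify $\sV Y'$ with $\sV Y$ by $x_j$. The self-dual lattices $L$ correspond to the pairs of lattices $(\sT,\sT')$ in $K$ with a prescribed ratio of volumes, modulo $p^\BZ$. Since $Y$ has height zero, each eigenline accounts for the pairs with one parity of $\log_p\vol\sT$.

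If $K$ is ramified, we can change this parity by a uniformizer of $K$, and we make the two parities opposite. If $K$ is unramified, they are opposite already. Indeed the canonical liftings for the two eigenlines have conjugate actions of $O_K$ on their Lie algebras, so their framings have heights of opposite parity. This proves the first assertion.

By Proposition \ref{p:FL}, the pair corresponding to $L$ contributes $\sum_\Lambda c_\Lambda\varphi_{\Lambda,L}(x)$. Now apply \eqref{eq:SW}.
\end{proof}

\subsection{The Fourier transform of the intersection numbers}

\begin{proposition}\label{p:fourier}
For $x_i\in D\smallsetminus V^\flat$, the supports of the cycles $A_i(v;x_i)$ and $B_i(v;\bar x_i)$ meet that of $\CC$ in proper schemes. There is a Schwartz function $\theta$ on $D$ such that, as functions of $x_i$,
\[
\kappa_i=\CS_h\varphi+\theta,\qquad\kappa_i^*=\CS_{-h}\wh\varphi-\wh\theta.
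\]
\end{proposition}

\begin{proof}
Choose $c\in D$ with $Q(c)=p^h$, and let $v'$ be the basis $v$ with $v_i$ replaced by $v_ic$. Proposition \ref{p:KR} applies to $v'$, and we use its model $\fB$. Put
\[
\BV^\flat=c^{-1}V^\flat\oplus\pair{\xi_1,\eta_1,\xi_2,\eta_2}.
\]
At every point of $\fY$ this subspace lifts rationally, since the flag is split there up to isogeny by the framing. So for $x\notin\BV^\flat$ the intersection $\fY\cap\jmath^{-1}Z(x)$ has no points, and it is a proper scheme. Only finitely many of the divisors in Proposition \ref{p:KR} meet $\fY$. This proves the first assertion.

Let $\Gamma\in G_0(\fY)\otimes\mathbb C$ be the class of $\CO_\fB\Lotimes_{\CO_\CM}\CO_\fC$, multiplied by the locally constant weights of the two models. For $x\notin\BV^\flat$ put
\[
I(x)=\chi\bigl(\Gamma\Lotimes_{\CO_\CN}\CO_{Z(x)}\bigr).
\]
By Lemma \ref{l:cone}, $\Gamma$ is a combination of horizontal curves, vertical curves and closed points. Closed points contribute zero to $I$. A vertical curve is proper and maps to $\CN^{\rm red}$, so it contributes a modular function by (LZ2). By transversality, the horizontal curves contribute $\sum_\zeta n_\zeta m_{\jmath(\zeta)}$, where $\zeta$ runs over the points of $\fY$ and $n_\zeta$ is the weight. Put $\phi=\sum_\zeta n_\zeta\one_{L_{\jmath(\zeta)}}$. Proposition \ref{p:point} shows that
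\begin{equation}\label{eq:I}
I=\CS_0\phi+\Theta,\qquad\Theta\text{ modular}.
\end{equation}

For a function $\Psi$ on $D^\pm\oplus\pair{\xi_1,\eta_1,\xi_2,\eta_2}$ and $a\in D^\pm$ put
\begin{align*}
\Psi_A(a)&=\iint\Psi(\eta_1+a+\sigma\xi_1+\tau\xi_2)\,\psi(\tau)\,d\sigma\,d\tau,\\
\Psi_B(a)&=\iint\Psi(\eta_2+a+\sigma\xi_1+\tau\xi_2)\,\psi(-\sigma)\,d\sigma\,d\tau.
\end{align*}
For a Schwartz function $\Psi$, Fourier inversion along $\pair{\xi_1,\xi_2}^\perp$ gives $\wh{\Psi_A}=(\wh\Psi)_B$. Both operations commute with $\CS_0$, since the $\xi_j$ and $\eta_j$ lie in $\BV^\flat$. So \eqref{eq:I} gives
\begin{equation}\label{eq:IAB}
I_A=\CS_0\phi_A+\Theta_A,\qquad I_B=\CS_0\wh{\phi_A}-\wh{\Theta_A}.
\end{equation}
By Proposition \ref{p:KR} and Lemma \ref{l:cone},
\[
I_A(a)=\pair{A_i(v';a),\CC},\qquad I_B(a)=\pair{B_i(v';\bar a),\CC}.
\]
At a point of $\fY$ we have $L_{\jmath(\zeta)}=uL_0$, with $u$ as in \eqref{eq:u}. The formulas for the action of $u$ show that $(\one_{uL_0})_A$ is the first function in \eqref{eq:heis}. Thus $\phi_A$ is the sum, over the pairs $(Y,Y')$, of the split analogues of $I_A$.

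Finally we return to $v$. We have $\kappa_i(x)=\nu_iI_A(c^{-1}x_i)$ and $\kappa_i^*(x)=\nu_i|p^h|^2I_B(\bar cx_i)$. The substitutions $c^{-1}$ and $\bar c$ are dual to each other, and $|p^h|^2$ is the factor by which the self-dual measure changes. They multiply $Q$ by $p^{-h}$ and by $p^h$, so they turn $\CS_0$ into $\CS_h$ and $\CS_{-h}$. By Lemma \ref{l:CM}, the first substitution turns $\nu_i\phi_A$ into $\varphi$. Hence \eqref{eq:IAB} gives the proposition, with $\theta(x_i)=\nu_i\Theta_A(c^{-1}x_i)$.
\end{proof}

\subsection{Proof of the AFL}
For regular $x\in D^3$, apply Proposition \ref{p:orb} to the function
\[
\ell(\Lambda)=\frac1{\log p}\,\frac d{ds}\Big|_{s=0}W_{T(x)}(\Phi_{\Lambda,s}),
\]
which has type $T(x)$. As functions of $x_i$ we then have $o_i=\partial W(\Phi)$ and $o_i^*=\partial W(w_i\Phi)$. Put $\delta=\kappa-o$.

Compare Lemma \ref{l:der}, for $h=h_i$, with Proposition \ref{p:fourier}. The terms $\CS_h\varphi$ and $\CS_{-h}\wh\varphi$ cancel, so $\delta$ satisfies (C1). It satisfies (C2) and (C3) by Proposition \ref{p:orb}(1) and Lemma \ref{l:C2}. Thus $\delta$ is a chain on $D^-$, and it vanishes by Proposition \ref{p:unique}(a).

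Suppose that $\val(t_1t_2t_3)=d$. Then a map $x_3\colon Y\to Y_3$ on $\CB_3(v^3)$ is an isomorphism, so that $A_3(v^3;x_3)=\diag(x)\CZ_\psi$. The properness assertion follows from Proposition \ref{p:fourier}. Moreover $\kappa_3(x)=\nu_3\Int(g_x,f)$, while Proposition \ref{p:orb}(2) gives
\[
o_3(x)=\frac{\nu_3}{\log p}\,\frac d{ds}\Big|_{s=0}\Orb(T(x),f,s).
\]
The equality $\delta_3=0$ is therefore the required identity. If $\val(t_1t_2t_3)\neq d$, then the two cycles lie in parts of $\CM$ of different heights, and the integrand of \eqref{eq:orb} vanishes. This completes the proof of Theorem \ref{th:AFL}.\qed

\end{document}
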